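\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\1}{\mathbf 1}
\newcommand{\de}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Phase separation and failure of strict convexity for gradient models with non-convex potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real-valued gradient models on $\Z^d$, $d\ge2$, whose even nearest-neighbour potential has a single non-degenerate global minimum. At low temperature and small tilt, the surface tension is known to be strictly convex and the scaling limit to be the Gaussian free field. We show that for a generic non-convex potential of this kind both statements fail at larger tilts.

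Suppose that a supporting line touches the potential at exactly two points $a<b$, where the curvatures are positive and different. Then at low temperature the surface tension is affine on a segment which almost fills $[a,b]e_1$. No ergodic gradient Gibbs measure has its tilt in this segment. At such a tilt, the variance of the height on a dyadic torus of side $N$ is at least $cN^2$, in every dimension. The proof recovers chessboard estimates in the direction of the tilt, where reflection positivity is lost, from a uniform bound on the powers of the non-self-adjoint transfer operator.
\end{abstract}

\section{Introduction}

A gradient model describes a random interface by a field $\psi:\Z^d\to\R$ with formal weight
$$
\exp\Big(-\beta\sum_{x}\sum_{i=1}^dV(\nabla_i\psi(x))\Big),\qquad \nabla_i\psi(x)=\psi(x+e_i)-\psi(x).
$$
The boundary condition imposes an average slope $u\in\R^d$, called the tilt. Three questions organise the theory. Is the surface tension $\sigma_\beta(u)$ strictly convex? Is every tilt realised by an ergodic gradient Gibbs measure? Does the field scale to the Gaussian free field?

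If $V$ is even and $0<c\le V''\le C$, all three answers are positive, see \cite{DGI00}, \cite{FS97} and \cite{NS97,GOS01}.

For non-convex $V$, positive answers are known in three regimes. Perturbations of convex potentials at high temperature are treated, for all tilts, in \cite{CDM09,CD12}. At low temperature and small tilt, strict convexity and the Gaussian scaling limit were obtained by renormalisation group methods in \cite{AKM16,Hil16,ABKM}. Hilger \cite{Hil20} removed the passage to a subsequence from these results; see also \cite{AK23}. At zero tilt, the Gaussian scaling limit was proved for mixtures of Gaussian weights by Biskup and Spohn \cite{BS11}. Buchholz, Cotar and Schweiger \cite{BCS26} extended it to a large class of monotone potentials at all temperatures.

Biskup and Koteck\'y \cite{BK07} proved that non-convexity can cause a phase transition. Their example is often quoted as evidence against strict convexity, but both of its phases have zero tilt, and it does not exhibit a flat piece of $\sigma_\beta$. They point out that their method does not reach non-zero tilt, because tilted measures are not reflection positive. Whether a non-convex potential has an ergodic gradient Gibbs measure for each non-zero tilt is called a hard open problem in \cite{BCS26}. Missing tilts are known to occur in the ferroelectric six-vertex model \cite{Agg22}, which is discrete and integrable and has hard constraints.

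In this paper we show that all three answers are negative, and that this is the typical behaviour at low temperature. Consider a generic non-convex even potential whose only global minimum is at $0$. An interval $(a,b)$ on which $V$ exceeds its convex envelope then produces a first-order transition between phases with tilts close to $ae_1$ and $be_1$. In particular, the restriction on the tilt in \cite{AKM16,ABKM,Hil20} cannot be dropped. The same conclusions hold for the potentials of \cite{BK07} when the softer Gaussian has a small weight.

The transition is caused by entropy. At zero temperature, each layer of edges in direction $e_1$ may choose the slope $a$ or $b$, and the order of the layers does not affect the energy. If $V''(a)\neq V''(b)$, the harmonic fluctuations favour equal slopes in neighbouring layers. This is an instance of order by disorder. For reflection positive models such effects can be established by chessboard estimates and Gaussian computations \cite{FILS78,KS82,BCK04,BK07}, and intermediate ergodic states can then be excluded as in \cite{BK06}. We follow this scheme. The new ingredient is a substitute for reflection positivity in direction $e_1$ (Proposition~\ref{prop:power}). It has to be accurate, since the gain per unit area of interface stays bounded as $\beta\to\infty$.

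\paragraph{Structure of the paper}
Section~\ref{sec:setting} introduces the model and the main results, Theorems~\ref{thm:flat}--\ref{thm:BK}. They are deduced there from a key theorem, Theorem~\ref{thm:key}, which contains a Peierls estimate for the tilted measure. Section~\ref{sec:transfer} proves the key theorem.

\paragraph{Notations}
\begin{itemize}
\item $C$ and $c$ are positive constants which depend only on $V$ and $d$.
\item $\Gamma$ is a positive constant which may also depend on $\beta$ and on other fixed parameters, but not on the size of the system. The values of $C$, $c$ and $\Gamma$ may vary between occurrences.
\item $\theta_x$ is the translation by $x$. Events are identified with their indicator functions.
\item A subset of a lattice is $*$-connected if it is connected by steps of $\ell^\infty$-length one.
\end{itemize}

\section{Setting and results}\label{sec:setting}

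\subsection{Gradient models}

Fix $d\ge2$ and let $\T_N=(\Z/N\Z)^d$. Let $\chi_N$ be the space of fields $\varphi:\T_N\to\R$ with mean zero. We identify it with the fields modulo constants. Fields modulo constants are integrated by setting one height to zero and using Lebesgue measure for the others. Following \cite{FS97}, the Gibbs measure with tilt $u\in\R^d$ is
$$
\gamma^u_{N,\beta}(\de\varphi)=\frac1{Z_{N,\beta}(u)}\exp\Big(-\beta\sum_{x\in\T_N}\sum_{i=1}^dV(u_i+\nabla_i\varphi(x))\Big)\de\varphi .
$$
We write $\E^u_N$ for its expectation. We also view it as the law, modulo constants, of the height function $\psi(x)=u\cdot x+\varphi(x)$ on $\Z^d$. The \emph{surface tension} is
$$
\sigma_\beta(u)=\lim_{N\to\infty}\sigma_{N,\beta}(u),\qquad \sigma_{N,\beta}(u)=-\frac1{\beta N^d}\ln Z_{N,\beta}(u).
$$
The limit exists under the assumptions below, see Lemma~\ref{lem:thermo}.

A \emph{gradient Gibbs measure} is a law $\mu$ of a function $\psi:\Z^d\to\R$ modulo constants with the following property. Given the heights outside a cube, the heights inside have a density proportional to $\exp(-\beta\sum_eV(\nabla\psi(e)))$, where the sum is over the edges which meet the cube. We say that $\mu$ is \emph{ergodic with tilt $u$} if it is invariant and ergodic under translations, has finite mean energy per edge, and satisfies $\E_\mu\nabla\psi(0)=u$.

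\subsection{Main results}

We assume that $V\in C^2(\R)$ is even and has the following properties.
\begin{itemize}
\item[(V1)] There is $p>1$ such that $c|s|^p-C\le V(s)\le C(1+|s|^p)$.
\item[(V2)] $V(s)>V(0)=0$ for $s\ne0$, and $\kappa:=V''(0)>0$.
\item[(V3)] For some $\tau\in\R$, the function $V(s)-\tau s$ attains its minimum at exactly two points $a<b$. The numbers $\kappa_a:=V''(a)$ and $\kappa_b:=V''(b)$ are positive and different.
\end{itemize}
For $0<\delta<(b-a)/2$ put
$$
\cI_\delta=\{u_1e_1:\ a+\delta\le u_1\le b-\delta\}.
$$
In the next three theorems, $V$ satisfies (V1)--(V3), $\delta$ is arbitrary, and $\beta\ge\beta_0(V,d,\delta)$.

\begin{thm}[Failure of strict convexity]\label{thm:flat}
The surface tension $\sigma_\beta$ is affine on $\cI_\delta$.
\end{thm}

\begin{thm}[Missing tilts]\label{thm:ergodic}
There is no ergodic gradient Gibbs measure with tilt in $\cI_\delta$.
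\end{thm}

Let $J(x)$ be the point of $\{a,b\}$ which is nearest to $\nabla_1\psi(x)$, with $J(x)=a$ in case of a tie. The third theorem says that the interface splits into domains of macroscopic size.

\begin{thm}[Phase separation]\label{thm:separation}
There is $r>0$, depending on $\beta$, such that the following holds under $\gamma^u_{N,\beta}$ for all $u\in\cI_\delta$ and all sufficiently large powers of two $N$.
\begin{enumerate}
\item $\E^u_N|\nabla_1\psi(x)-J(0)|\le\delta/4$ whenever $|x|\le rN$.
\item $\operatorname{Var}\varphi(0)\ge(\delta rN/4)^2$.
\item There is a smooth function $f$ with mean zero on $(\R/\Z)^d$, independent of $N$, such that with probability at least $1/3$,
$$
\Big|N^{-\frac{d+2}2}\sum_{x\in\T_N}f(x/N)\varphi(x)\Big|\ge\frac\delta2N^{d/2}.
$$
\end{enumerate}
In particular, the field is not tight in the scaling of the Gaussian free field.
\end{thm}

The results also cover mixtures of two centred Gaussians. For $\kappa>1$ let
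\begin{equation}\label{eq:BK}
e^{-\beta V_\beta(s/\sqrt\beta)}=e^{-\kappa s^2/2}+e^{-\beta}e^{-s^2/2}.
\end{equation}
After rescaling the field by $\sqrt\beta$, this is the model of \cite{BK07} with ratio of stiffnesses $\kappa$ and ratio of weights $e^{\beta}$.

\begin{thm}[The Biskup--Koteck\'y model]\label{thm:BK}
For every $\kappa>1$, Theorems~\ref{thm:flat}--\ref{thm:separation} hold with $V_\beta$ in place of $V$, where $\tau=b=\sqrt{2\kappa/(\kappa-1)}$, $a=b/\kappa$ and $\beta\ge\beta_0(\kappa,d,\delta)$.
\end{thm}

\begin{remark}
Condition (V3) is generic among non-convex potentials satisfying (V1) and (V2). Indeed, non-convexity and superlinear growth give a supporting line with at least two contact points. An arbitrarily $C^2$-small even perturbation with compact support then achieves (V3), and (V3) is stable under small perturbations of this kind. An explicit example is
$$
V(s)=s^6-12s^4+75s^2 .
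$$
Here $V(s)-108s+44=(s-1)^2(s-2)^2(s^2+6s+11)$, so $a=1$, $b=2$, $\kappa_a=36$ and $\kappa_b=54$. This potential also satisfies the assumptions of \cite{Hil20}. Hence, at one and the same low temperature, its surface tension is uniformly convex near $0$ and affine on most of $[1,2]e_1$.
\end{remark}

\begin{remark}
Our proof needs the tilt to be parallel to a coordinate axis. It also says nothing about the case $\kappa_a=\kappa_b$, in which the harmonic fluctuations do not distinguish the two slopes.
\end{remark}

\subsection{Key theorem and proofs of the main results}

\subsubsection{Reformulation of the model}

We multiply the heights by $\sqrt\beta$. With $v_0=\min_s(V(s)-\tau s)$, define
$$
w(s)=e^{-\beta V(s/\sqrt\beta)},\qquad k(s)=w(s)\,e^{\sqrt\beta\tau s+\beta v_0}.
$$
Put $s_j=\sqrt\beta\,j$ for $j\in\{a,b\}$, $D=s_b-s_a$ and $\rho(s)=\operatorname{dist}(s,\{s_a,s_b\})$.

Edges in direction $e_1$ are called \emph{longitudinal}, and all others \emph{transverse}. The \emph{label} of the edge $(x,x+e_1)$ is $J(x)$. The \emph{deviation} $\rho(e)$ of an edge with rescaled gradient $s$ is $\rho(s)$ if the edge is longitudinal, and $|s|$ if it is transverse. Since the gradients sum to zero around a plaquette,
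\begin{equation}\label{eq:plaquette}
\text{a plaquette which carries both labels has an edge with }\rho(e)\ge D/4 .
\end{equation}

\begin{lemma}\label{lem:weights}
The functions $w$ and $k$ are continuous and positive, and $w$ is even. As $\beta\to\infty$,
$$
w(s)\to e^{-\kappa s^2/2},\qquad k(s_j+s)\to e^{-\kappa_js^2/2}\quad(j=a,b),
$$
locally uniformly. There is $c_0>0$ such that $w(s)\le Ce^{-4c_0|s|}$ and $k(s)\le Ce^{-4c_0\rho(s)}$ for $\beta\ge1$. The same holds for \eqref{eq:BK}, with $\kappa_a=\kappa$, $\kappa_b=1$ and the choice $v_0=-\tau^2/(2\kappa)$.
\end{lemma}

\begin{proof}
The limits follow from Taylor's formula. By (V1) and (V3) we have $V(s)-\tau s-v_0\ge c\min(y^2,y)$, where $y=\operatorname{dist}(s,\{a,b\})$. Hence $-\ln k\ge c\min(\rho^2,\sqrt\beta\rho)\ge c(\rho-1)$. The bound on $w$ follows in the same way from (V2). For \eqref{eq:BK}, completing the squares gives $k(s)=e^{-\kappa(s-s_a)^2/2}+e^{-(s-s_b)^2/2}$, and all claims are immediate.
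\end{proof}

From now on we use only Lemma~\ref{lem:weights}, the inequality $\kappa_a\ne\kappa_b$, and (V1) with constants that may depend on $\beta$. Theorem~\ref{thm:BK} is therefore proved together with the other three theorems.

\subsubsection{The Peierls estimate and conclusions}

Let $\ell$ be a power of two. The \emph{block} with index $z\in\Z^d$ is the box
$$
(z_1,\ell z_2,\dots,\ell z_d)+[0,2]\times[0,\ell]^{d-1}.
$$
Connectivity of blocks refers to their indices. A block is \emph{good} if all its longitudinal edges have the same label, and \emph{bad} otherwise. Nearest-neighbour blocks share a longitudinal edge, so the label is constant along a path of good blocks. Blocks on the torus are defined by projection.

\begin{thm}[Peierls estimate at non-zero tilt]\label{thm:key}
Fix $\delta$ as above and $\eta\in(0,1)$. There are $\ell$ and $\beta_0$ such that for every $\beta\ge\beta_0$ there is $\Gamma$ with the following property. For every sufficiently large power of two $N$ there is an affine function $g_N$ such that, for all $u\in\cI_\delta$,
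\begin{enumerate}
\item $|\sigma_{N,\beta}(u)-g_N(u)|\le\Gamma/N$;
\item $\E^u_N\exp\big(c_0\sum_{e\ \mathrm{longitudinal}}\rho(e)\big)\le\exp(CN^d+\Gamma N^{d-1})$;
\item $\gamma^u_{N,\beta}(\text{all blocks in $\cS$ are bad})\le e^{\Gamma N^{d-1}}\eta^{|\cS|}$ for every set $\cS$ of blocks of $\T_N$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:transfer}. To draw the conclusions we need two lemmas of a standard kind. The first one transfers large deviation bounds from the torus to ergodic Gibbs measures. Similar arguments appear in \cite{She05,KL14}, and we include a proof for the present setting.

\begin{lemma}\label{lem:thermo}
Fix $\beta$ and $u\in\R^d$. The limit $\sigma_\beta(u)$ exists. If $\mu$ is an ergodic gradient Gibbs measure with tilt $u$, and $f\ge0$ is a $\mu$-integrable function of finitely many gradients, then
$$
\E_\mu f\le\liminf_{N\to\infty}N^{-d}\ln\E^u_N\exp\Big(\sum_{x\in\T_N}f\circ\theta_x\Big).
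$$
\end{lemma}

\begin{proof}
In this proof the heights are not rescaled. By (V1), if $|\psi-\psi'|\le1$ at both ends of an edge, then on this edge
\begin{equation}\label{eq:glue}
\beta V(\nabla\psi)\le\Gamma(1+|\nabla\psi'|^p).
\end{equation}
In particular $Z_N:=Z_{N,\beta}(u)\ge e^{-\Gamma N^d}$. Integration along a spanning tree gives $\E^u_N\exp(\Gamma^{-1}\sum_e|\nabla\psi(e)|^p)\le e^{\Gamma N^d}$. By Jensen's inequality and translation invariance,
\begin{equation}\label{eq:moment}
\E_N^u|\nabla\psi(0)|^p\le\Gamma .
\end{equation}

\emph{Existence of the limit.} Let $Q_N=\{0,\dots,N-1\}^d$, and let $\partial Q_N$ be its outermost layer of sites. Let $Z_N^{\psi'}$ be the integral of the Boltzmann weight of the edges in $Q_N$ over all $\psi\in\R^{Q_N}$ with $|\psi-\psi'|\le1$ on $\partial Q_N$. We write $Z_N^{\rm aff}$ if $\psi'(x)=u\cdot x$. By \eqref{eq:glue}, $Z_N^{\rm aff}\le e^{\Gamma N^{d-1}}Z_N$.

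By \eqref{eq:moment}, with probability at least $1/2$ the sum of $|\nabla\psi|^p$ over the torus edges with both ends in $\partial Q_N$ is at most $\Gamma N^{d-1}$. On this event, and with $\psi(0)=0$, the rounding of $\psi|_{\partial Q_N}$ to the nearest integers takes at most $e^{\Gamma N^{d-1}\ln N}$ values. One of these values $\psi'$ therefore satisfies $Z_N^{\psi'}\ge e^{-\Gamma N^{d-1}\ln N}Z_N$. Extend it by $\psi'(x+Ne_i)=\psi'(x)+Nu_i$.

Fill a much larger cube $Q_n$ with those translates of $Q_N$ by $N\Z^d$ which avoid $\partial Q_n$. Keep $\psi$ within distance one of $\psi'$ on their boundaries, and within distance one of $u\cdot x$ at the uncovered sites. Then \eqref{eq:glue} gives
$$
\liminf_{n\to\infty}n^{-d}\ln Z_n^{\rm aff}\ge N^{-d}\ln Z_N-\Gamma N^{-1}\ln N .
$$
Thus $N^{-d}\ln Z_N$ and $N^{-d}\ln Z_N^{\rm aff}$ converge to the same finite limit.

\emph{The inequality.} Fix a small $\eps>0$. The constants below may depend on $\mu$ but not on $\eps$. Let $Q'\subset Q\subset Q_N$ be concentric cubes, where $Q'$ and $Q$ have sides $(1-2\eps)N$ and $(1-\eps)N$ up to rounding. Sample $\psi$ from $\mu$, normalised so that $\psi-u\cdot x$ has mean zero in $Q_N$. By the ergodic theorem the gradient of this function, viewed on the unit cube, tends weakly to zero in $L^p$. By Rellich's theorem,
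$$
N^{-d-p}\sum_{x\in Q_N}|\psi(x)-u\cdot x|^p\to0\quad\text{in probability}.
$$
Interpolating between $\psi$ and $u\cdot x$ with cut-off functions of slope $C/(\eps N)$, we see that the probabilities of the following events tend to one.
\begin{itemize}
\item[$E_1$:] The heights outside $Q$ have an extension to $Q$ which is affine with slope $u$ on $Q'$, and for which the sum of $1+|\nabla\psi|^p$ over the edges meeting $Q\setminus Q'$ is at most $\Gamma\eps N^d$.
\item[$E_2$:] The heights in $Q$ have an extension to a torus configuration with tilt $u$, for which the sum of $1+|\nabla\psi|^p$ over the edges not contained in $Q$ is at most $\Gamma\eps N^d$.
\end{itemize}
On $E_1$, the partition function in $Q$ with boundary condition $\psi$ is at least $e^{-\Gamma\eps N^d}Z_N$, by \eqref{eq:glue} and the first part.

Let $F$ be the sum of the translates of $f$ which are supported in $Q$. Consider the conditional expectation of $\1_{E_2}e^F$ given the heights outside $Q$. Bound the weights of the edges leaving $Q$ by a constant, except for one, which is used to integrate out the additive constant. Then attach the extension from $E_2$ and integrate over all heights outside $Q$ within distance one of it. By \eqref{eq:glue},
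$$
\E_\mu\big[\1_{E_1\cap E_2}e^F\big]\le e^{\Gamma\eps N^d}\,\E^u_Ne^F .
$$
Under $\mu$ we have $N^{-d}F\to(1-\eps)^d\E_\mu f$ in probability. The claim follows by letting first $N\to\infty$ and then $\eps\to0$.
\end{proof}

Let $f_R$ be the indicator function of the event that the block with index $0$ belongs to a $*$-connected set of $R$ bad blocks. Let $c_d^n$ bound the number of $*$-connected sets of $n$ blocks which contain a given block, and put $C_d=2ec_d$. We always take $\eta$ so small that $C_d\eta\le1/2$.

\begin{lemma}\label{lem:contour}
Let $\mathbb P$ be a translation invariant law of a height function on $\Z^d$ modulo constants. Suppose that $\E f_R\le\zeta+(C_d\eta)^R$ for all $R\ge1$. Then
$$
\mathbb P(J(x)\ne J(0))\le C\eta+C\zeta(1+|x|).
$$
\end{lemma}

\begin{proof}
By the triangle inequality we may assume that $x$ lies on a coordinate axis. The two edges then lie in blocks $z$ and $z'$ on a coordinate line, with $|z-z'|\le|x|$. Suppose that no block $y\in[z,z']$ belongs to a $*$-connected set of $1+\operatorname{dist}(y,\{z,z'\})$ bad blocks. Then $z$ and $z'$ are good. Moreover, each $*$-cluster of bad blocks which meets $[z,z']$ is finite, and it separates neither $z$ nor $z'$ from infinity.

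For a finite $*$-connected subset of $\Z^d$, the $*$-neighbours which can be joined to infinity by a nearest-neighbour path in its complement form a nearest-neighbour connected set (\cite[Lemma~2.23]{Kes86}, see also \cite{Tim13}). We can therefore walk around each of these clusters along good blocks, and $J(x)=J(0)$. A union bound over $y$ finishes the proof.
\end{proof}

We record a consequence of Theorem~\ref{thm:key}(iii). For $R\le N/(2\ell)$, let $Y_R$ be the sum of the translates of $f_R$ over the $N^d\ell^{1-d}$ blocks of the torus. It is at most the total size of the $*$-clusters of at least $R$ bad blocks. Summing over all possible families of such clusters gives
\begin{equation}\label{eq:YR}
\E_N^ue^{Y_R}\le e^{\Gamma N^{d-1}}\prod_{\substack{\cS\ *\text{-connected}\\|\cS|\ge R}}\big(1+(e\eta)^{|\cS|}\big)
\le\exp\big(\Gamma N^{d-1}+N^d\ell^{1-d}(C_d\eta)^R\big).
\end{equation}

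\begin{proof}[Proof of Theorem~\ref{thm:flat}]
By Theorem~\ref{thm:key}(i) and Lemma~\ref{lem:thermo}, the restriction of $\sigma_\beta$ to $\cI_\delta$ is a pointwise limit of affine functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ergodic}]
Suppose that $\mu$ is ergodic with tilt $u\in\cI_\delta$. The function $\ell^{1-d}\sum_{x\in\T_N}f_R\circ\theta_x$ is an average of translates of $Y_R$. By H\"older's inequality it also satisfies \eqref{eq:YR}. Lemma~\ref{lem:thermo} gives $\E_\mu f_R\le(C_d\eta)^R$ for every $R$. Together with Theorem~\ref{thm:key}(ii), it also gives $\E_\mu\rho(e)\le C$ for longitudinal edges. By Lemma~\ref{lem:contour} with $\zeta=0$,
$$
\E_\mu|\nabla_1\psi(x)-J(0)|\le C(\beta^{-1/2}+\eta)\qquad\text{for all }x\in\Z^d .
$$
Averaging over $x$ and using ergodicity, we obtain $\delta\le\E_\mu|u_1-J(0)|\le C(\beta^{-1/2}+\eta)$. This is false if first $\eta$ is chosen small and then $\beta$ large.
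\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
By \eqref{eq:YR} and Jensen's inequality, $\E^u_Nf_R\le\Gamma/N+(C_d\eta)^R$ for $R\le N/(2\ell)$. Since $f_R$ decreases in $R$, this holds for all $R$ after enlarging $\Gamma$. Theorem~\ref{thm:key}(ii) and Lemma~\ref{lem:contour} give
$$
\E_N^u|\nabla_1\psi(x)-J(0)|\le C(\beta^{-1/2}+\eta)+\Gamma(1+|x|)/N .
$$
This proves (i) if we choose $\eta$, $\beta$ and $r<1/4$ in this order.

Let $m=\lfloor rN\rfloor$. Summing (i) along the first axis yields
$$
\E_N^u|\varphi(me_1)-\varphi(0)-m(J(0)-u_1)|\le m\delta/4 .
$$
Since $|J(0)-u_1|\ge\delta$, translation invariance gives $2\E_N^u|\varphi(0)|\ge3m\delta/4$. It also gives $\E_N^u\varphi(0)=0$, and (ii) follows.

For (iii), let $g\ge0$ be smooth with integral one and support in the ball of radius $r$, and put $f=-\partial_1g$. By \eqref{eq:moment}, $\E_N^u|\varphi(0)|\le\Gamma N$. Summation by parts therefore shows that
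$$
X_N:=N^{-d-1}\sum_xf(x/N)\varphi(x)=N^{-d}\sum_xg(x/N)\nabla_1\varphi(x)+o(1)\quad\text{in }L^1 .
$$
By (i), $\E_N^u|X_N-(J(0)-u_1)|\le\delta/4+o(1)$. Hence $|X_N|\ge\delta/2$ with probability at least $1/2-o(1)$.
\end{proof}

\section{Transfer operator analysis}\label{sec:transfer}

We first describe the idea. Let $T$ be the transfer operator in direction $e_1$, let $\lambda$ be its spectral radius, and let
$$
A=N^{d-1}
$$
be the area of a cross-section. A Gaussian computation shows that two consecutive steps with opposite labels have norm at most $e^{-cA}\lambda^2$. If $T$ were self-adjoint, the stretches between such defects would have norm $\lambda^n$, and a Peierls estimate would follow. At non-zero tilt this identity is not available. We replace it by
$$
\|T^n\|\le e^{\eps A}\lambda^n\qquad\text{for all }n,
$$
where $\eps$ is much smaller than $c$.

To prove this bound we use reflection positivity in the transverse directions. It allows us to make both ends of a long slab almost flat at a small cost. Near flat ends the model is almost Gaussian, and a high power of the Gaussian transfer operator is almost of rank one. The slab can then be glued to its image under $\psi(x_1,y)\mapsto-\psi(-x_1,y)$, a symmetry which preserves the tilt. Repeating this periodically bounds $\lambda$ from below.

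Throughout this section $N$ is a power of two, and the heights are rescaled by $\sqrt\beta$.

\subsection{The transfer operator and single step estimates}

\subsubsection{Definitions}

To tune the model to coexistence we use the weights
$$
k_t(s)=k(s)e^{t(s-s_a)/D},\qquad|t|\le t_0 .
$$
The number $t_0$ depends only on $d,\kappa,\kappa_a,\kappa_b$ and is fixed in \eqref{eq:t0}. Put $z_a=1$ and $z_b=e^t$. By Lemma~\ref{lem:weights}, $k_t(s_j+s)\to z_je^{-\kappa_js^2/2}$ locally uniformly in $s$ and uniformly in $t$. Moreover $k_t\le Ce^{-2c_0\rho}$ for large $\beta$. We say that a statement holds \emph{eventually} if it holds for all sufficiently large $\beta$ and $N$ and all $|t|\le t_0$.

Let $\LL=(\Z/N\Z)^{d-1}$. The \emph{slab} $\Lambda_n=\{0,\dots,n\}\times\LL$ consists of the \emph{layers} $\{i\}\times\LL$. \emph{Step} $i$ consists of all edges within and between the layers $i$ and $i+1$. The sum of the deviations of these edges is denoted by $\rho_i$.

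Let $X$ be the Euclidean space of functions on $\LL$ with mean zero, and let $X_h=\{\varphi\in X:\max|\varphi|\le h\}$. Define $M(\varphi)=\prod_{e}w(\nabla\varphi(e))^{1/2}$, where the product is over the edges of $\LL$. The \emph{transfer operator} $T$ on $L^2(X)$ has the kernel
$$
T(\varphi,\varphi')=\sqrt A\,M(\varphi)M(\varphi')\int_\R\prod_{y\in\LL}k_t\big(\varphi'(y)-\varphi(y)+s\big)\,\de s .
$$
Here $s$ is the increment of the mean height. We denote the spectral radius of $T$ by $\lambda$. Since $M$ is even,
\begin{equation}\label{eq:symmetry}
T(\varphi',\varphi)=T(-\varphi,-\varphi').
\end{equation}

For a function $F\ge0$ of the gradients in $\Lambda_n$, let $T^n[F]$ be the operator obtained by inserting $F$ into the integral which defines $T^n$. Then
$$
\mathcal Z_n[F]=\sqrt A\,\langle M,T^n[F]M\rangle
$$
is the integral of $F$ over all heights in $\Lambda_n$ modulo constants, with weight $w$ on transverse edges and $k_t$ on longitudinal edges. We put $T_j=T[\text{all labels equal }j]$. We will use
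\begin{equation}\label{eq:crude}
\|M\|\le e^{CA},\qquad T(\varphi,\varphi')\le e^{CA}M(\varphi)M(\varphi'),\qquad\big\|T[e^{c_0\rho_0}]\big\|_{\rm HS}\le e^{CA}.
\end{equation}
These bounds follow by using one longitudinal edge to integrate over $s$, and a spanning tree of $\LL$ to integrate over $X$. In particular, $T$ is compact.

\subsubsection{Transverse chessboard estimates}

We call a finite measure on the gradient configurations of $\Lambda_n$ \emph{admissible} if it is invariant under the translations of $\LL$, and invariant and reflection positive under the reflections in the hyperplanes of sites $\{x_i=\text{const}\}$, $i\ge2$.

Let $\ell$ divide $N/2$, and cover $\LL$ by the closed \emph{tiles} $\ell y+[0,\ell]^{d-1}$. Suppose that $F\ge0$ depends only on the configuration over one tile. Successive reflections in the faces of the tiles produce one image of $F$ over each tile. Let $F^\sharp$ be the product of these $A/\ell^{d-1}$ images. The chessboard estimate states that
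\begin{equation}\label{eq:chess}
\nu\Big(\prod_yF_y\Big)\le\prod_y\nu(F_y^\sharp)^{\ell^{d-1}/A}
\end{equation}
if $\nu$ is admissible and $F_y\ge0$ depends on the configuration over the tile $y$. The products run over all tiles. See \cite{FILS78,Bis09}, and \cite[Theorem~4.2]{BK07} for gradient fields. A tile with $\ell=1$ is called a \emph{cell}. For a probability measure and a function over one cell, \eqref{eq:chess} gives $\nu(F)^A\le\nu(F^\sharp)$.

Consider a measure given by a product of edge weights, with $w$ on the transverse edges and with longitudinal weights that depend only on the step. It is admissible, because the two halves are conditionally independent mirror images given the heights on the reflecting hyperplanes. Admissibility passes to marginals on shorter slabs and to limits in total variation. In particular, $\mathcal Z_n$ is admissible.

We need a second example. Let $S$ be a product of factors $T$, $T_a$ and $T_b$. The top eigenspace of $S^*S$ contains a non-negative function, so it is not orthogonal to $M$. The normalised vectors $(S^*S)^iM$ therefore converge to a unit vector $v'\ge0$ with $\|Sv'\|=\|S\|$. With $v=Sv'/\|S\|$, define the probability measure
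$$
\nu_S(F)=\langle v,S[F]v'\rangle/\|S\| .
$$
It is a limit of marginals of product-weight measures on longer slabs, and so it is admissible.

\begin{lemma}[Flattening]\label{lem:flat}
Let $\nu$ be an admissible probability measure. Let $\mathcal R$ be a set of steps such that $\nu(e^{c_0\rho_i})\le e^{LA}$ for $i\in\mathcal R$.
\begin{enumerate}
\item Every edge $e$ of these steps satisfies $\nu\big(\exp(2^{1-d}c_0\rho(e))\big)\le e^L$.
\item Choose at most four layers which belong to these steps. The event that each of them has oscillation at most $h$, and that all deviations in the steps $\mathcal R$ are at most $h'$, has probability at least
$$
\big(1-C_L/h-C_L|\mathcal R|/h'\big)_+^A .
$$
Here $C_L$ depends only on $L$, $c_0$ and $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each edge lies over at most $2^{d-1}$ cells. Hence the function $F$ in (i) satisfies $F^\sharp\le e^{c_0\rho_i}$, and (i) follows from \eqref{eq:chess}.

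For (ii), divide the height axis into bins of length $h$, with an independent uniformly distributed offset. The offset may be measured from the height at any fixed site without changing the joint law. If we take this site on a reflecting hyperplane and condition on the offset, we see that the joint law is again reflection positive. So \eqref{eq:chess} also applies to functions of the heights and the bins.

Two heights at distance $s$ lie in different bins with probability at most $s/h$. Let $F$ be the event that, over a given cell, each chosen layer lies in a single bin and all deviations in the steps $\mathcal R$ are at most $h'$. By (i) we have $\nu(F)\ge1-C_L/h-C_L|\mathcal R|/h'$. Neighbouring cells overlap, so on $F^\sharp$ each chosen layer lies entirely in one bin. The claim follows from $\nu(F^\sharp)\ge\nu(F)^A$.
\end{proof}

\subsubsection{The Gaussian operators}

For $j\in\{a,b\}$, define $G_j$ in the same way as $T$, with $e^{-\kappa s^2/2}$ in place of $w$ and $z_je^{-\kappa_js^2/2}$ in place of $k_t$. This operator is self-adjoint. Let $\lambda_j$ be its norm and $\Omega_j$ its positive normalised top eigenfunction. Put $\lambda_*=\max(\lambda_a,\lambda_b)$.

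\begin{lemma}\label{lem:gauss}
The function $\Omega_j$ is even. There are constants $C$ and $c_*>0$, depending only on $d,\kappa,\kappa_a,\kappa_b$, such that for $N\ge4$:
\begin{enumerate}
\item $|\ln(\lambda_j/z_j^A)|\le CA$ and $\|\Omega_j\1_{X_1}\|\ge e^{-CA}$.
\item For all integers $K\ge1$ and all $\varphi,\varphi'\in X_h$,
$$
\bigg|\ln\frac{G_j^K(\varphi,\varphi')}{\lambda_j^K\,\Omega_j(\varphi)\Omega_j(\varphi')}\bigg|\le\frac{C(1+h^2)}K\,A .
$$
\item $\|G_aG_b\|=\|G_bG_a\|\le e^{-c_*A}\lambda_a\lambda_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a real orthonormal basis of $X$ which diagonalises the Laplacian. The eigenvalues are $\mu_q=\sum_i(2-2\cos q_i)$, where $q\ne0$ runs through $(2\pi/N)\Z^{d-1}\cap(-\pi,\pi]^{d-1}$. Define $\omega=\omega_{j,q}>0$ and $\alpha=\alpha_{j,q}$ by
$$
\cosh\omega=1+\frac{\kappa\mu_q}{2\kappa_j},\qquad\alpha=\kappa_j\sinh\omega=\sqrt{\kappa\kappa_j\mu_q+\kappa^2\mu_q^2/4}.
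$$
Then $G_j$ is $z_j^A(2\pi/\kappa_j)^{1/2}$ times the tensor product over $q$ of the operators on $L^2(\R)$ with kernels
$$
\exp\Big(-\frac{\kappa_j}2\big[(x^2+y^2)\cosh\omega-2xy\big]\Big).
$$
By Mehler's formula, this operator equals $(2\pi/\kappa_j)^{1/2}e^{-\omega/2}U_{j,q}$. Here $U_{j,q}$ has the simple eigenvalues $1,e^{-\omega},e^{-2\omega},\dots$, its top eigenfunction is $\Omega(x)=(\alpha/\pi)^{1/4}e^{-\alpha x^2/2}$, and
$$
\frac{U_{j,q}^K(x,y)}{\Omega(x)\Omega(y)}=(1-e^{-2K\omega})^{-1/2}\exp\Big(-\alpha\,\frac{e^{-K\omega}(x^2+y^2)-2xy}{2\sinh K\omega}\Big).
$$
Since $\sinh K\omega\ge K\sinh\omega$, the last exponent has modulus at most $\kappa_j(x^2+y^2)/K$. Both $\omega$ and $\alpha$ are comparable to $|q|$, and at most $CN^{d-2}$ modes have a given value of $|q|_\infty$. Comparison with an integral gives
$$
-\sum_q\ln(1-e^{-2K\omega_{j,q}})\le CA/K,\qquad\sum_q|\ln\alpha_{j,q}|\le CA .
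$$
This proves (ii) and the first part of (i). It also shows that $\Omega_j\ge e^{-CA}$ on $X_1$. The set $X_1$ contains the orthogonal projection of $[0,1]^\LL$, so its volume is at least $A^{-1/2}$. This completes the proof of (i).

Since $\kappa_a\ne\kappa_b$, we have $\alpha_{a,q}\ne\alpha_{b,q}$. Thus $U_{a,q}$ and $U_{b,q}$ are compact positive contractions whose eigenspaces for the eigenvalue one intersect trivially. Hence $\|U_{a,q}U_{b,q}\|<1$. This norm is a continuous function of $\mu_q$, so it is at most $1-c$ for $2\le\mu_q\le4(d-1)$. At least $A/2$ modes lie in this range, which proves (iii).
\end{proof}

By Lemma~\ref{lem:gauss}(i) we can fix $t_0$ such that
\begin{equation}\label{eq:t0}
\lambda_b\le e^{-3A}\lambda_a\ \text{ for }t=-t_0,\qquad\lambda_a\le e^{-3A}\lambda_b\ \text{ for }t=t_0 .
\end{equation}
For $|t|\le t_0$ we then have $e^{-CA}\le\lambda_j\le e^{CA}$.

\subsubsection{Comparison with the Gaussian operators}

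Fix $K$, $h'$ and $\eps$. Consider the configurations on $\Lambda_K$ in which all labels equal $j$ and all deviations are at most $h'$. Subtract $s_j$ from all longitudinal gradients; this only shifts the integration variables $s$. The slab has $O(KA)$ edges, and the weights converge locally uniformly. Therefore, eventually,
\begin{equation}\label{eq:compare}
\text{on these configurations the integrands of $T^K$ and $G_j^K$ agree up to a factor $e^{\pm\eps A}$.}
\end{equation}

\begin{lemma}\label{lem:compare}
Fix $\eps>0$, $h>0$ and $K\ge1$. Eventually the following holds for $j=a,b$.
\begin{enumerate}
\item $T^K(\varphi,\varphi')\ge e^{-\eps A}G_j^K(\varphi,\varphi')$ for all $\varphi,\varphi'\in X_h$.
\item $\lambda\ge e^{-\eps A}\lambda_*$.
\item $\|T\|\le e^{\eps A}\lambda_*$, $\ \|T_j\|\le e^{\eps A}\lambda_j$, and $\ \|T_aT_b\|,\|T_bT_a\|\le e^{(\eps-c_*)A}\lambda_*^2$.
\end{enumerate}
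\end{lemma}

\begin{proof}
(i) The kernel $G_j^K(\varphi,\varphi')$ is a Gaussian integral over the heights in the layers $1,\dots,K-1$ and the mean height of layer $K$. The means of the layers decouple from the other variables and have expectation zero. The expected field is therefore harmonic, for the conductances $\kappa$ and $\kappa_j$, with boundary values $\varphi$ and $\varphi'$. By the maximum principle it is bounded by $h$. Every gradient has variance at most $1/\min(\kappa,\kappa_j)$.

\v Sid\'ak's inequality \cite{Sid67} states that $\mathbb P(\max_i|Y_i|\le y)\ge\prod_i\mathbb P(|Y_i|\le y)$ for every centred Gaussian vector $Y$. Hence all gradients are bounded by $2h+y$ with probability at least $(1-2e^{-cy^2})^{d(K+1)A}$. For a large fixed $y$ this exceeds $e^{-\eps A/2}$. Now apply \eqref{eq:compare} with $\eps/2$.

(ii) Let $\xi=\Omega_j\1_{X_1}$. For any fixed $K'$, part (i) and Lemma~\ref{lem:gauss} show that eventually $T^{K'}\xi\ge e^{-CA}\lambda_j^{K'}\xi$, with $C$ independent of $K'$. Since $T$ preserves positivity, iteration gives $\lambda\ge e^{-CA/K'}\lambda_j$. Take $K'\ge C/\eps$.

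(iii) Let $S$ be one of the operators in question. We may assume that $\|S\|\ge e^{-CA}$, as otherwise there is nothing to prove. By \eqref{eq:crude}, the measure $\nu_S$ then satisfies the hypothesis of Lemma~\ref{lem:flat} for all its steps, with $L\le C$. Let $E$ be the event that all deviations are at most $h'$. For a large fixed $h'$ we get $\nu_S(E)\ge e^{-\eps A/3}$, and hence $\|S\|\le e^{\eps A/3}\|S[E]\|$.

Eventually $h'<D/4$. Then, by \eqref{eq:plaquette}, the label is constant in each step on $E$. By \eqref{eq:compare}, the kernel of $S[E]$ is at most $e^{\eps A/3}$ times the kernel of $G_a+G_b$, $G_j$, $G_aG_b$ or $G_bG_a$, respectively. The claim follows from Lemma~\ref{lem:gauss}(iii) and $2\le e^{\eps A/3}$.
\end{proof}

\subsection{Slabs of arbitrary length}

\subsubsection{The powers of the transfer operator}

Lemma~\ref{lem:compare} gives only $\|T^n\|\le e^{2n\eps A}\lambda^n$. The next proposition shows that the error does not accumulate.

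\begin{prop}[Power bound]\label{prop:power}
For every $\eps>0$, eventually
$$
\|T^n\|\le e^{\eps A}\lambda^n\qquad\text{for all }n\ge0 .
$$
\end{prop}

\begin{proof}
We may assume that $\eps<\min(1,c_*/4)$, and we prove the bound with $9\eps$. We will fix parameters $h$, $K$ and $h'$, in this order, depending only on $\eps$, $V$ and $d$. We apply Lemma~\ref{lem:compare} with $\eps/K$ in place of $\eps$. Thus
\begin{equation}\label{eq:Kstep}
\|T\|^K\le e^{2\eps A}\lambda^K,\qquad\lambda_*^K\le e^{\eps A}\lambda^K .
\end{equation}
Let $\lambda'>\lambda$. The sequence $\|T^n\|/\lambda'^n$ tends to zero, so it is maximal at some $n$. It suffices to show that $\|T^n\|\le e^{9\eps A}\lambda^n$ for this $n$, because we can then let $\lambda'\downarrow\lambda$. If $n\le2K$, this follows from \eqref{eq:Kstep}. So let $n=m+2K$ with $m\ge1$, and put $\nu=\nu_{T^n}$.

\emph{Step 1: Flattening the ends.} By maximality, $\|T^{n-K}\|\le\lambda^{-K}\|T^n\|$. Hence every function $F\ge0$ of the first $K$ steps, or of the last $K$ steps, satisfies
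\begin{equation}\label{eq:ends}
\nu(F)\le\lambda^{-K}\|T^K[F]\| .
\end{equation}
By \eqref{eq:crude} and \eqref{eq:Kstep}, these $2K$ steps satisfy the hypothesis of Lemma~\ref{lem:flat} with a constant $L$ that does not depend on $K$.

Choose $h\ge1$ with $C_L/h\le\eps/4$. Then choose $K$ so that the bound in Lemma~\ref{lem:gauss}(ii) is at most $\eps A$. Finally choose $h'$ with $2KC_L/h'\le\eps/4$. Let $E$ be the event that all deviations in these $2K$ steps are at most $h'$, and that the layers $0$, $K$, $n-K$ and $n$ have oscillation at most $h$. By Lemma~\ref{lem:flat},
$$
\nu(E)\ge(1-\eps/2)^A\ge e^{-\eps A}.
$$

\emph{Step 2: Each end has a single label.} On $E$ the label is constant in each of the $2K$ steps, by \eqref{eq:plaquette}. There are $4^K$ sequences of labels, and eventually $4^K\le e^{\eps A}$. So one of them occurs together with $E$ with probability at least $e^{-2\eps A}$. By \eqref{eq:ends} and Lemma~\ref{lem:compare}, a sequence which changes label within the first or the last $K$ steps has probability at most
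$$
\lambda^{-K}\|T\|^{K-2}\max(\|T_aT_b\|,\|T_bT_a\|)\le e^{(2\eps-c_*)A}<e^{-2\eps A}.
$$
Our sequence therefore has a single label $i$ in the first $K$ steps and a single label $j$ in the last $K$ steps.

\emph{Step 3: Upper bound on the norm.} For $l\in\{a,b\}$ put $\xi_l=\Omega_l\1_{X_h}$. Restrict $T^K$ to the configurations with label $l$, deviations at most $h'$ and both end layers in $X_h$. By \eqref{eq:compare} and the choice of $K$, the restricted kernel is at most $e^{2\eps A}\lambda_l^K\xi_l(\varphi)\xi_l(\varphi')$. We insert this bound at both ends in the definition of $\nu$. Since $v$, $v'$ and $\xi_l$ have norm at most one, Step 2 gives
\begin{equation}\label{eq:upper}
\|T^n\|\le e^{6\eps A}(\lambda_i\lambda_j)^K\,Y,\qquad Y:=\langle\xi_i,T^m\xi_j\rangle .
\end{equation}

\emph{Step 4: Lower bound on the spectral radius.} By Lemma~\ref{lem:compare}(i) and the choice of $K$,
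$$
T^K(\varphi,\varphi')\ge e^{-2\eps A}\lambda_l^K\xi_l(\varphi)\xi_l(\varphi')\qquad\text{for all }\varphi,\varphi'\in X .
$$
The functions $\xi_l$ are even, so \eqref{eq:symmetry} gives $\langle\xi_j,T^m\xi_i\rangle=Y$. Therefore
$$
T^KT^mT^KT^m\xi_i\ge e^{-4\eps A}(\lambda_i\lambda_j)^KY^2\,\xi_i .
$$
It follows that $\lambda^{m+K}\ge e^{-2\eps A}(\lambda_i\lambda_j)^{K/2}Y$. With \eqref{eq:upper} and \eqref{eq:Kstep} we conclude that
$$
\|T^n\|\le e^{8\eps A}\lambda_*^K\lambda^{m+K}\le e^{9\eps A}\lambda^n .
$$
\end{proof}

\subsubsection{The Peierls estimate in a slab}

\begin{prop}\label{prop:peierls}
For every $\eta\in(0,1)$ there is $\ell$ such that eventually, for all $n$ and all sets $\cS$ of blocks in $\Lambda_n$,
$$
\mathcal Z_n[\text{all blocks in $\cS$ are bad}]\le e^{CA}\lambda^n\eta^{|\cS|}.
$$
\end{prop}

\begin{proof}
Choose a power of two $\ell$ with $3\exp(-c_*\ell^{d-1}/2)\le\eta^2$, and put $\eps=c_*/8$. A block extends over two steps. By \eqref{eq:plaquette}, a bad block is of at least one of the following types:
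\begin{itemize}
\item[$B_1$:] one of its edges has deviation at least $D/4$;
\item[$B_2$:] all its labels are $a$ in the first step and $b$ in the second;
\item[$B_3$:] all its labels are $b$ in the first step and $a$ in the second.
\end{itemize}
We have $T^2[B_2^\sharp]=T_aT_b$ and $T^2[B_3^\sharp]=T_bT_a$. On $B_1^\sharp$ the total deviation in the two steps is at least $2^{-d-1}\ell^{1-d}DA$. By \eqref{eq:crude},
$$
\|T^2[B_1^\sharp]\|\le\exp(CA-c\,\ell^{1-d}DA).
$$
Since $D\to\infty$, Lemma~\ref{lem:compare} shows that eventually $\|T^2[B_i^\sharp]\|\le e^{(3\eps-c_*)A}\lambda^2$ for all three types.

Choose $\cS'\subset\cS$ with $|\cS'|\ge|\cS|/2$ such that the first indices of its blocks all have the same parity. Assign a type to each block of $\cS'$. Let $r_y$ be the number of blocks of $\cS'$ over the tile $y$, and let $F_y$ be the event that they have the assigned types. Then $T^n[F_y^\sharp]$ is a product of $r_y$ operators $T^2[B_i^\sharp]$ and $r_y+1$ powers of $T$. Proposition~\ref{prop:power} gives
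$$
\mathcal Z_n[F_y^\sharp]\le e^{CA}\lambda^ne^{(4\eps-c_*)r_yA}=e^{CA}\lambda^ne^{-c_*r_yA/2}.
$$
We apply \eqref{eq:chess} and sum over the types. This yields the bound $e^{CA}\lambda^n\big(3e^{-c_*\ell^{d-1}/2}\big)^{|\cS'|}$, which proves the claim.
\end{proof}

\subsubsection{Coexistence on the infinite cylinder}

The operator $T$ is compact and has a strictly positive kernel. By Jentzsch's theorem \cite[Theorem~V.6.6]{Sch74}, $\lambda$ is an algebraically simple eigenvalue, and the rest of the spectrum has smaller modulus. The corresponding unit eigenvectors $v_R$ of $T$ and $v_L$ of $T^*$ are positive. Thus $\lambda^{-n}T^n$ converges in norm to a projection of rank one. Its norm is $1/\langle v_L,v_R\rangle$, which is eventually at most $e^A$ by Proposition~\ref{prop:power}. The formula
$$
\nu_t(F)=\frac{\langle v_L,T^n[F]v_R\rangle}{\lambda^n\langle v_L,v_R\rangle}
$$
defines a translation invariant probability measure on the gradient configurations of $\Z\times\LL$. It is mixing in direction $e_1$. Its marginal on any slab is a limit of normalised marginals of the measures $\mathcal Z_n$, and so it is admissible. The eigenvalue equations and \eqref{eq:crude} give $v_L,v_R\le e^{CA}M$. Hence, for functions $F\ge0$ on $\Lambda_n$,
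\begin{equation}\label{eq:cyl}
\nu_t(F)\le e^A\lambda^{-n}\|T^n[F]\|,\qquad\nu_t(F)\le e^{CA}\lambda^{-n}\mathcal Z_n[F].
\end{equation}
In particular, Lemma~\ref{lem:flat}(i) applies to every edge, with $L\le C$.

Let $H(n)$ be the height at $(n,0)$ minus the height at $(0,0)$.

\begin{lemma}\label{lem:coex}
Fix $\eps>0$. For all sufficiently large $\beta$ and $N$ there is $t=t_N\in[-t_0,t_0]$ such that
$$
\nu_t\big(|H(n)-ns_j|\le\eps Dn\big)\ge1/3\qquad\text{for }j=a,b\text{ and }1\le n\le N .
$$
\end{lemma}

\begin{proof}
Let $t=-t_0$, and consider the longitudinal edges of one step over one cell. By \eqref{eq:chess}, \eqref{eq:cyl}, Lemma~\ref{lem:compare} and \eqref{eq:t0}, the probability that they all have label $b$ is eventually at most $(e^A\|T_b\|/\lambda)^{1/A}\le1/4$. By \eqref{eq:plaquette}, the probability that both labels occur is at most $C/D$. Hence $\nu_{-t_0}(J(0)=b)<1/2$. In the same way $\nu_{t_0}(J(0)=b)>1/2$.

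The operators $T$ and $T[J(0)=b]$ are continuous in $t$ in Hilbert--Schmidt norm, and $\lambda$ is an isolated simple eigenvalue. So $\nu_t(J(0)=b)$ is continuous in $t$, and it equals $1/2$ for some $t=t_N$. We fix this value.

Let $\eta$ be small, and take $\ell$ from Proposition~\ref{prop:peierls}. Apply that proposition and \eqref{eq:cyl} to the union of $i$ widely separated translates of a finite set $\cS$. By mixing,
$$
\nu_t(\text{all blocks in $\cS$ are bad})^i\le e^{CA}\eta^{i|\cS|}.
$$
Letting $i\to\infty$, we see that this probability is at most $\eta^{|\cS|}$. The periodic extension of $\nu_t$ to $\Z^d$ thus satisfies $\E f_R\le(C_d\eta)^R$ for $R\le N/(2\ell)$. Hence Lemma~\ref{lem:contour} applies with $\zeta=2^{-N/(2\ell)}$. For large $N$ it gives $\nu_t(J(x)\ne J(0))\le C\eta$ whenever $|x|\le N$. Therefore
$$
\nu_t\big(|H(n)-n\sqrt\beta J(0)|\big)\le Cn(1+\eta D)\le\eps Dn/6
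$$
if $\eta$ is small and $\beta$ is large. The claim follows from Markov's inequality, since $1/2-1/6=1/3$.
\end{proof}

\subsection{Back to the torus and proof of Theorem~\ref{thm:key}}

\subsubsection{A lower bound at fixed tilt}

Put $\eps=\delta/(4(b-a))$, and let $t=t_N$ be given by Lemma~\ref{lem:coex}. For $u\in\cI_\delta$, let $\widetilde Z_N(u)$ be the partition function of the rescaled field on $\T_N$ with tilt $u$, with weight $w$ on transverse edges and $k_t$ on longitudinal edges. Along each circle in direction $e_1$ the gradients add up to
$$
S^*=\sqrt\beta\,u_1N .
$$
Since $\ln(k_t/w)$ is affine,
\begin{equation}\label{eq:affine}
\ln\widetilde Z_N(u)-\ln Z_{N,\beta}(u)\ \text{ is an affine function of }u,
\end{equation}
and the normalised measure is the rescaling of $\gamma^u_{N,\beta}$.

\begin{prop}\label{prop:lower}
For every sufficiently large $\beta$ there is $\Gamma$ such that $\widetilde Z_N(u)\ge e^{-\Gamma A}\lambda^N$ for all large $N$ and all $u\in\cI_\delta$.
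\end{prop}

\begin{proof}
We assemble the torus from four slabs with almost flat ends. Their height increments have to add up to $S^*$ with a bounded error. Write $\nu=\nu_t$ and $n=N/2-2$. Let $h\ge1$ be a large constant, which may depend on $\beta$. Call a pair $(i,S)$ with $0\le i\le n$ \emph{attainable} if
\begin{equation}\label{eq:attain}
\nu\big(\text{the layers $0$ and $i$ have oscillation at most $h$, and }|H(i)-S|\le2h\big)\ge e^{-hA}.
\end{equation}

\emph{Step 1: Typical pairs are attainable.} Use bins of length $h$ as in the proof of Lemma~\ref{lem:flat}. For $q\in\Z$, let $E_q$ be the event that, over the cell at the origin, layer $0$ lies in one bin and layer $i$ lies in the bin $q$ places higher. On $E_q$ we have $|H(i)-hq|\le h$. On $E_q^\sharp$, in addition, both layers have oscillation at most $h$. So if $\nu(E_q^\sharp)\ge e^{-hA}$, the pair $(i,H(i))$ is attainable on $E_q$.

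Let $\mathcal Q$ be the set of the remaining $q$ with $|q|\le N^2$. Since neighbouring cells overlap, $(\bigcup_{\mathcal Q}E_q)^\sharp=\bigcup_{\mathcal Q}E_q^\sharp$. By \eqref{eq:chess},
$$
\nu\Big(\bigcup_{q\in\mathcal Q}E_q\Big)\le(2N^2+1)^{1/A}e^{-h}\le3e^{-h}.
$$
The probability that no $E_q$ occurs is at most $C/h$. The probability that $E_q$ occurs with $|q|>N^2$ is at most $\Gamma/(hN)$, because $\nu(|H(i)|)\le\Gamma N$. Hence $(i,H(i))$ is attainable with probability at least $1-\Gamma/h$, where $\Gamma$ does not depend on $h$.

\emph{Step 2: Four attainable pairs with the right sum.} Let $H'$ be an independent copy of $H$, and put $\Delta(i)=H(i)+H'(n-i)$. Call $i\in\{0,\dots,n-1\}$ \emph{regular} if the pairs $(i,H(i))$ and $(n-i,H'(n-i))$ are attainable and $|\Delta(i+1)-\Delta(i)|\le h$.

By Lemma~\ref{lem:flat}(i), the increments of $\Delta$ have second moments at most $\Gamma$. Together with Step 1, this shows that a given $i$ is irregular with probability at most $\Gamma/h$. By the Cauchy--Schwarz inequality we can fix $h$ so that
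$$
\E\sum_{i\text{ irregular}}|\Delta(i+1)-\Delta(i)|\le\eps Dn/10 .
$$
Let $I=[n(s_a+\eps D),\,n(s_b-\eps D)]$. By Lemma~\ref{lem:coex}, with probability at least $1/9$ we have $\Delta(0)\ge\max I$ and $\Delta(n)\le\min I$. Since $1/9>1/10$, there is a realisation in which this holds and the sum above is at most $\eps Dn$. In this realisation the intervals between $\Delta(i)$ and $\Delta(i+1)$ cover $I$. Hence every point of $I$, outside a set of measure at most $\eps Dn$, is within distance $h$ of $\Delta(i)$ for a regular $i$.

For large $N$, the interval of length $4\eps Dn$ centred at $S^*/2$ is contained in $I$. So there is $S$ such that $S$ and $S^*-S$ both lie in $I$ and avoid the exceptional set. We obtain four attainable pairs $(n_l,S_l)$ with
$$
\sum_{l=1}^4n_l=2n=N-4,\qquad\Big|\sum_{l=1}^4S_l-S^*\Big|\le2h .
$$

\emph{Step 3: Gluing.} Divide the $N$ layers of the torus into four consecutive slabs with $n_l+1$ layers. Restrict the gradients in the $l$-th slab to the event in \eqref{eq:attain} for $(n_l,S_l)$. By \eqref{eq:cyl}, this slab has weight at least $e^{-(C+h)A}\lambda^{n_l}$.

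It remains to integrate over the three relative additive constants. We require that three of the four connecting edges over $0\in\LL$ have gradient in $[0,1]$. The fourth then has gradient at most $10h+3$ in modulus. Consequently all $4A$ connecting edges have gradients bounded by $12h+3$. On this range $k_t\ge1/\Gamma$. Thus $\widetilde Z_N(u)\ge e^{-\Gamma A}\lambda^{N-4}$, and the claim follows from $\lambda\le e^{CA}$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:key}}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Take $\ell$ from Proposition~\ref{prop:peierls}, let $\beta$ be large, and put $t=t_N$. Removing the longitudinal edges between the layers $N-1$ and $0$ turns the torus into the slab $\Lambda_{N-1}$. Let $\rho'$ be the total deviation of the removed edges. Since $k_te^{c_0\rho}\le C$, every function $F\ge0$ of the gradients in the slab satisfies
\begin{equation}\label{eq:cut}
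\widetilde Z_N(u)\,\E^u_N\big[Fe^{c_0\rho'}\big]\le e^{CA}\mathcal Z_{N-1}[F].
\end{equation}
Take $F=1$. Propositions~\ref{prop:power} and \ref{prop:lower} give
$$
e^{-\Gamma A}\lambda^N\le\widetilde Z_N(u)\le e^{CA}\lambda^N\qquad\text{for all }u\in\cI_\delta .
$$
Neither $t_N$ nor $\lambda$ depends on $u$, so (i) follows from \eqref{eq:affine}.

For (ii), take $F=\exp(c_0\sum_{i=0}^{N-2}\rho_i)$ in \eqref{eq:cut}. By \eqref{eq:crude} the right-hand side is at most $e^{CN^d}$. Now divide by $\widetilde Z_N(u)$ and use $\lambda\ge e^{-CA}$.

For (iii), discard from $\cS$ the blocks which contain a removed edge. There are at most $2A$ of them. Let $F$ be the event that all remaining blocks are bad. By \eqref{eq:cut} and Propositions~\ref{prop:peierls} and \ref{prop:lower},
$$
\gamma^u_{N,\beta}(\text{all blocks in $\cS$ are bad})\le e^{\Gamma A}\eta^{|\cS|-2A}.
$$
Absorbing $\eta^{-2A}$ into $e^{\Gamma A}$ completes the proof.
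\end{proof}

\end{document}
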